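\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cov}{\mathrm{cov}}

\title{The cover time of the vertex-reinforced jump process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Ding, Lee, and Peres, the cover time of a reversible Markov chain is governed by the maximum of a Gaussian free field. This article proves a counterpart for a non-Markovian process, the vertex-reinforced jump process. On every finite network, the local time spent at the starting point before covering is determined, up to universal constants, by the extremes of the horospherical field of the $\HH^{2|2}$ sigma model.

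We then find these extremes on the torus of side $n$ in dimensions $d\geq 3$, for large edge weights $\beta$. The field has tails $\exp(-\Theta(\beta T^d))$, and the process takes $n^d\exp(\Theta((\beta^{-1}\log n)^{1/d}))$ steps to visit every vertex. Thus arbitrarily weak reinforcement delays covering by more than any power of $\log n$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The cover time of a random walk on a finite graph is the first time at which every vertex has been visited. For reversible Markov chains it is well understood. Ding, Lee, and Peres~\cite{DLP} used the Ray--Knight isomorphism theorem to express it, up to universal constants, through the maximum of the Gaussian free field (GFF), and sharp forms of this relation were found in~\cite{Ding,Zhai}. On the torus of side $n$ in $d\geq3$ the simple random walk needs of order $n^d\log n$ steps, and even the fluctuations are known~\cite{Belius}.

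This article treats the same two questions for a walk with memory: what determines the cover time on a general graph, and how large is it on the torus? The walk is the \emph{vertex-reinforced jump process} (VRJP). To our knowledge neither question had been answered for it. Our results are as follows.
\begin{itemize}
\item A cover time theorem for the VRJP on an arbitrary finite network, in which the $\HH^{2|2}$ model takes the place of the GFF (Theorem~\ref{thm:cover}).
\item Upper and lower bounds for the tails of the $\HH^{2|2}$ field in $d\geq3$ at large $\beta$, which match up to constants in the exponent (Theorem~\ref{thm:tail}).
\item The order of the minimum of this field on the torus, and the resulting growth rate of the cover time (Theorem~\ref{thm:torus}).
\end{itemize}

\subsection{Cover times on general networks}

Let $\Lambda$ be a finite set with edge weights $\beta_{ij}$. The VRJP $(X_s)_{s\geq0}$ starts at a vertex $a$ and has jump rates
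\begin{equation}\label{eq:vrjp}
\P[X_{s+ds}=j\mid \cF_s,\ X_s=i]=\beta_{ij}L^j_s\,ds,\qquad L^j_s=1+\int_0^s 1_{X_u=j}\,du .
\end{equation}
Sabot and Tarr\`es~\cite{ST} proved that the limits $t_i=\lim_{s\to\infty}\log(L^i_s/L^a_s)$ exist, and that they are distributed as the horospherical field of the $\HH^{2|2}$ model pinned at $a$. We call $t$ the \emph{mixing field}. Let $T_\cov$ be the cover time, and set
\begin{equation}\label{eq:rhoW}
\rho=\sqrt{(L^a_{T_\cov})^2-1},\qquad W=\max_{i\in\Lambda}|e^{-t_i}-1| .
\end{equation}
Theorem~\ref{thm:cover} gives a universal constant $C$ such that, for all $u>0$ and $K\geq1$,
\begin{equation}\label{eq:intro-cover}
\P(\rho\leq u,\ W>Ku)+\P(W\leq u,\ \rho>Ku)\leq CK^{-1/3}.
\end{equation}
In particular, each quantile of one of $\rho$ and $W$ is bounded by a constant times any higher quantile of the other, with a constant that does not depend on the network.

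When all weights are multiplied by a large constant, the VRJP is close to a simple random walk until it covers, and $t$ is close to a GFF. In this limit \eqref{eq:intro-cover} becomes the relation of~\cite{DLP} between the local time at the root and the maximum of the GFF. The estimate holds equally at strong reinforcement, where $t$ is far from Gaussian and $W$ can be exponentially large in the diameter.

\subsection{Cover times on the torus}

Consider the torus of side $n$ in $d\geq3$ with constant weights $\beta\geq\beta_0(d)$. Theorem~\ref{thm:tail} states that
\begin{equation}\label{eq:intro-tail}
e^{-C\beta T^d}\leq \P(t_x\leq -T)\leq e^{-c\beta T^d},\qquad 1\leq T\leq \tfrac13|x-a|_\infty .
\end{equation}
The power $d$ reflects the cheapest way of making a deep valley: the field descends with slope of order one across a ball of radius $T$.

The cover time is set by the deepest of these valleys. If $N_\cov$ is the number of jumps up to time $T_\cov$, Theorem~\ref{thm:torus} shows that, with probability tending to one,
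\begin{equation}
n^d\exp\Big(c\Big(\frac{\log n}{\beta}\Big)^{1/d}\Big)\leq N_\cov\leq n^d\exp\Big(C\Big(\frac{\log n}{\beta}\Big)^{1/d}\Big).
\end{equation}
The same bounds hold for $T_\cov$.

\subsection{Proof ideas}

Given $t$, the VRJP is a time change of a reversible Markov chain. The Markovian theory therefore compares $\rho$ with the maximum of a GFF whose conductances are random. The work lies in comparing this maximum with the extremes of $t$ itself.

We use an exact identity for the value of $t$ at one vertex. A one-vertex identity cannot normally be applied at an extremal vertex, since selecting the vertex biases its law. Here, however, the identity remains true for every vertex that is chosen by watching the walk. The Ray--Knight theorem shows that the local times contain enough information to choose a vertex that is nearly extremal.

For the tails we start from a Ward identity that bounds moments of $e^{-t_x}$ by moments of an effective resistance. On its own it only reaches moments of order $\beta$. We apply it separately in $r^{d-1}$ thin cones, each at a cost $e^{Cr}$, and then recombine the cones by monotonicity. The orders of the moments add, and this reaches moments of order $\beta r^{d-1}$.

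\subsection{Structure of this article}

Section~\ref{sec:field} collects the properties of the mixing field that we need. Section~\ref{sec:cover} proves the cover time theorem and Section~\ref{sec:tails} proves the tail bounds. These two sections are independent, and they are combined in Section~\ref{sec:torus}. Appendix~\ref{app:potential} contains short proofs of two known distributional identities.

\subsection{Related literature and future directions}

\paragraph{Related literature}
The VRJP was first studied in~\cite{DV}, and the $\HH^{2|2}$ model was introduced in~\cite{Zirn}. Disertori, Spencer, and Zirnbauer~\cite{DSZ} bounded the moments of $\cosh(t_x-t_y)$ up to order $\beta^{1/8}$, for $d\geq3$ and large $\beta$. This gives tails that are exponential in $T$, and hence only a bound of order $\log n$ on the extremes. The idea of closing a Ward identity with a resistance estimate is theirs. Integrability of $e^{t_x}$ in the transient phase is studied in~\cite{Rap,BLPS}.

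For gradient models with fast-growing convex potentials, tails of the form $\exp(-cT^d)$ were obtained by Magazinov and Peled~\cite{MP}. Their method uses log-concavity, which the non-local determinant in the law of $t$ puts out of reach. We rely instead on the random potential of~\cite{STZ,SZ} and on Poudevigne's monotonicity theorem~\cite{Pou}.

\paragraph{Future directions}
Our upper bounds on the torus require large $\beta$, and we do not identify the constants in the exponents. It is natural to expect the power $d$ in \eqref{eq:intro-tail} to persist throughout the transient phase, with a constant given by a variational problem.

\subsection{Notation and conventions}

A \emph{network} $(\Lambda,\beta)$ is a finite set with $|\Lambda|\geq2$, together with weights $\beta_{ij}=\beta_{ji}\geq0$, $\beta_{ii}=0$, whose support is a connected graph. Sums over $\{i,j\}$ count each edge once. We write $\|\cdot\|_p$ for the norm in $L^p(\P)$. Positive constants $c,C$ may change from line to line. They are universal in Section~\ref{sec:cover}, and depend only on $d$ in Sections~\ref{sec:tails} and~\ref{sec:torus}.

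\section{The mixing field}\label{sec:field}

This section recalls the representation of the VRJP as a mixture of Markov chains, and derives the identities on which the rest of the article is based.

\subsection{The Sabot--Tarr\`es representation}

For $t\in\R^\Lambda$ we use throughout the notation
\begin{equation}
\psi_i=e^{t_i},\qquad w_i=e^{-t_i},\qquad c_{ij}=\beta_{ij}\psi_i\psi_j .
\end{equation}
Let $R(x)$ be the effective resistance between $a$ and $x$ for the conductances $c_{ij}$, and let $\sigma^2=\max_xR(x)$. Let $D(t)$ be the sum over spanning trees of the product of their conductances. On $\{t:t_a=0\}$ define
\begin{equation}\label{eq:nu}
\nu^\beta_a(dt)=\exp\Big(-\sum_{\{i,j\}}\beta_{ij}(\cosh(t_i-t_j)-1)\Big)\sqrt{D(t)}\,\prod_{i\neq a}\frac{e^{-t_i}\,dt_i}{\sqrt{2\pi}} .
\end{equation}

\begin{theorem}[Sabot--Tarr\`es \cite{ST}, see also \cite{STZ}]\label{thm:ST}
For the VRJP started at $a$, the limits $t_i=\lim_{s\to\infty}\log(L^i_s/L^a_s)$ exist almost surely and have joint law $\nu^\beta_a$. Conditionally on $t$, and in the time scale $\sum_i((L^i_s)^2-1)$, the process is the Markov chain with jump rates $\frac12\beta_{ij}\psi_j/\psi_i$.
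\end{theorem}

Adding a constant $h$ to $t$ multiplies $D(t)$ by $e^{2(|\Lambda|-1)h}$. Two properties of \eqref{eq:nu} follow at once.
\begin{itemize}
\item \emph{Change of root.} If $F$ depends only on differences of $t$, then $\int F\psi_y\,d\nu_a^\beta=\int F\,d\nu_y^\beta$.
\item \emph{Cut vertices.} Suppose that the network consists of two networks $\Lambda_1\ni a$ and $\Lambda_2$ glued at a single vertex $y$. Then $t|_{\Lambda_1}$ and $(t-t_y)|_{\Lambda_2}$ are independent, and they are the mixing fields of $\Lambda_1$ rooted at $a$ and of $\Lambda_2$ rooted at $y$.
\end{itemize}
The density decays doubly exponentially, so all moments of $\psi_i$ and $w_i$ are finite.

\subsection{Integration by parts at one vertex}

\begin{lemma}\label{lem:one}
Let $x\neq a$.
\begin{enumerate}
\item[(i)] $(w_x-1)^2/R(x)$ is distributed as the square of a standard Gaussian variable.
\item[(ii)] $\E F(t_x)=\E[\psi_xF(-t_x)]$ for all $F\geq0$. In particular $\E\psi_x=1$.
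\item[(iii)] For $p\geq2$,
\begin{equation}\label{eq:ward}
\E w_x^p=\E w_x^{p-2}+(2p-1)\,\E[R(x)w_x^{p-2}],
\end{equation}
and hence
\begin{equation}\label{eq:ward2}
\|w_x\|_p^2\leq 1+2p\,\|R(x)\|_{p/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=w_x/R(x)$. By Lemma~\ref{lem:IG}, the conditional density of $t_x$ given $b$ is
\begin{equation}\label{eq:IG}
\varphi_b(s)=\sqrt{\frac b{2\pi}}\;e^{-b(\cosh s-1)-s/2}.
\end{equation}
For (i), note that $(w_x-1)^2/R(x)=g^2$ with $g=2\sqrt b\sinh(t_x/2)$. The even part of $\varphi_b(s)\,ds$ is $(2\pi)^{-1/2}e^{-g^2/2}dg$. Part (ii) is the relation $\varphi_b(-s)=e^s\varphi_b(s)$.

For (iii), integration by parts gives $\E[(b\sinh t_x+\frac12)F(t_x)\mid b]=\E[F'(t_x)\mid b]$. The choice $F(s)=e^{-(p-1)s}/b$ yields \eqref{eq:ward}. By H\"older's inequality the right-hand side of \eqref{eq:ward} is at most $\|w_x\|_p^{p-2}(1+2p\|R(x)\|_{p/2})$.
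\end{proof}

\subsection{Vertices chosen by watching the walk}

For $r>0$ let
\begin{equation}
\gamma=\sqrt{1+r^2},\qquad \tau_r=\inf\{s: L^a_s\geq\gamma\}.
\end{equation}
Almost surely $\tau_r<\infty$ and $X_{\tau_r}=a$. The next lemma rests on the familiar fact that a restarted VRJP is again a VRJP.

\begin{lemma}\label{lem:select}
Fix $r>0$, write $\tau=\tau_r$, and let $x$ be an $\cF_\tau$-measurable random vertex. Then
\begin{equation}\label{eq:mart}
\E[\psi_x\mid\cF_\tau]=L^x_\tau/\gamma,
\end{equation}
and, for all $y>0$,
\begin{equation}\label{eq:select}
\P\big(|L^x_\tau w_x-\gamma|>y\sigma\big)\leq y^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
After time $\tau$, use the rescaled local times $\tilde L^i=L^i/L^i_\tau$. The rate of jumps from $i$ to $j$ per unit of $\tilde L^i$ is $\tilde\beta_{ij}\tilde L^j$, where $\tilde\beta_{ij}=\beta_{ij}L^i_\tau L^j_\tau$. By the strong Markov property of $(X,L)$ and Theorem~\ref{thm:ST}, the field
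\begin{equation}
\tilde t_i=t_i-\log(L^i_\tau/\gamma)
\end{equation}
has conditional law $\nu_a^{\tilde\beta}$ given $\cF_\tau$. Thus \eqref{eq:mart} follows from Lemma~\ref{lem:one}(ii).

The conductances defined by $(\tilde\beta,\tilde t)$ are $\gamma^2c_{ij}$. On $\{x\neq a\}$ we therefore have
\begin{equation}
\frac{(\tilde w_x-1)^2}{\tilde R(x)}=\frac{(L^x_\tau w_x-\gamma)^2}{R(x)},
\end{equation}
and this has conditional mean one by Lemma~\ref{lem:one}(i). On $\{x=a\}$ we have $L^x_\tau w_x=\gamma$. Since $R(x)\leq\sigma^2$, Markov's inequality gives \eqref{eq:select}.
\end{proof}

\subsection{Monotonicity}

\begin{theorem}[Poudevigne \cite{Pou}]\label{thm:mono}
Let $(\Lambda,\beta^-)$ and $(\Lambda,\beta^+)$ be networks with $\beta^-\leq\beta^+$. For every non-zero $\lambda\in[0,\infty)^\Lambda$ and every convex $f\colon(0,\infty)\to[0,\infty)$,
\begin{equation}
\int f\Big(\sum_i\lambda_i\psi_i\Big)\,d\nu_a^{\beta^+}\leq\int f\Big(\sum_i\lambda_i\psi_i\Big)\,d\nu_a^{\beta^-}.
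\end{equation}
\end{theorem}

In~\cite{Pou} the vector $\psi$ appears as a ratio of Green's functions, which has the same law by~\cite{STZ}. We need a version that also allows vertices to be merged. Given a map $\pi\colon\Lambda'\to\Lambda$ and weights $\beta'$ on $\Lambda'$, let $(\pi_*\beta')_{uv}$ be the total weight of the edges that $\pi$ sends to $\{u,v\}$, for $u\neq v$.

\begin{corollary}\label{cor:mono}
Let $(\Lambda',\beta')$ and $(\Lambda,\beta)$ be networks, and suppose that $\pi(a')=a$ and $\pi_*\beta'\leq\beta$. Then, for non-zero $\lambda\in[0,\infty)^{\Lambda'}$ and $f$ as above,
\begin{equation}
\int f\Big(\sum_{i\in\Lambda'}\lambda_i\psi_{\pi(i)}\Big)\,d\nu_a^{\beta}\leq\int f\Big(\sum_{i\in\Lambda'}\lambda_i\psi_i\Big)\,d\nu_{a'}^{\beta'}.
\end{equation}
\end{corollary}

\begin{proof}
We first show that merging two vertices $u,v$ does not increase the expectation. We may assume that $v$ is not the root. Add $K$ to the weight of $\{u,v\}$, and use $g=\sqrt K(t_v-t_u)$ as a coordinate in place of $t_v$. As $K\to\infty$, the ratio $D/(K\psi_u\psi_v)$ tends to the spanning tree sum of the merged network. Hence the density \eqref{eq:nu} converges pointwise to the density of the merged network times a standard Gaussian density in $g$. The claim follows from Theorem~\ref{thm:mono} and the lemmas of Scheff\'e and Fatou.

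Repeated merging produces the network $(\pi(\Lambda'),\pi_*\beta')$. Attach the remaining vertices of $\Lambda$ one at a time as leaves, using edges of $\beta$. By the cut vertex property this does not change the expectation. Finally raise the weights to $\beta$ and apply Theorem~\ref{thm:mono}.
\end{proof}

\section{Cover times on general networks}\label{sec:cover}

We first record what the Markovian theory gives for fixed $t$. We then use Lemma~\ref{lem:select} to replace the Gaussian field by $t$ itself.

\subsection{The Ray--Knight isomorphism in a fixed environment}

Given $t$, let $\eta$ be the GFF with conductances $c_{ij}$ and $\eta_a=0$, independent of the walk. Then $\eta_x$ has variance $R(x)$. Set $M=\E[\max_x\eta_x\mid t]$. Since $\eta_a=0$,
\begin{equation}\label{eq:gauss}
\sigma\leq\sqrt{2\pi}\,M,\qquad \E[\max_x|\eta_x|\mid t]\leq2M .
\end{equation}
The Gaussian Poincar\'e inequality bounds the variance of $\max_x\eta_x$ by $\sigma^2$. Hence
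\begin{equation}\label{eq:cheb}
\P(\min_x\eta_x>-M/2\mid t)\leq 4\sigma^2/M^2 .
\end{equation}

Define $q_x(r)=((L^x_{\tau_r})^2-1)w_x^2$, so that
\begin{equation}\label{eq:Lq}
(L^x_{\tau_r}w_x)^2=w_x^2+q_x(r),\qquad q_a(r)=r^2 .
\end{equation}
The chain in Theorem~\ref{thm:ST} has jump rates $c_{ij}/(2\psi_i^2)$. Thus $\frac12q_x(r)$ is its local time at $x$, normalised by the reversible measure $2\psi_x^2$. We use three known facts, all conditional on $t$.
\begin{itemize}
\item The generalised second Ray--Knight theorem~\cite{EKMRS}:
\begin{equation}\label{eq:RK}
(q_x(r)+\eta_x^2)_{x\in\Lambda}\overset{d}{=}((\eta_x+r)^2)_{x\in\Lambda}.
\end{equation}
\item Zhai's stochastic domination~\cite[Theorem~3.1]{Zhai}, which also follows from~\cite{Lupu}:
\begin{equation}\label{eq:Zhai}
\big(\sqrt{q_x(r)}\big)_{x\in\Lambda}\preceq(\max(\eta_x+r,0))_{x\in\Lambda}.
\end{equation}
\item For $x\neq a$, excursions from $a$ that reach $x$ occur at rate $1/R(x)$. Hence
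\begin{equation}\label{eq:hit}
\P(q_x(r)>0\mid t)=1-e^{-r^2/(2R(x))}.
\end{equation}
\end{itemize}

The next lemma is a local time form of the theorem of~\cite{DLP}, proved as in~\cite{Zhai}.

\begin{lemma}\label{lem:quenched}
For all $r,m,k>0$,
\begin{align}
\P\big(\max_x|q_x(r)-r^2|>2rm+m^2\mid t\big)&\leq 4M/m,\label{eq:blanket}\\
\P(\rho>kM\mid t)&\leq 12/k,\label{eq:rhoup}\\
\P(\rho<M/k\mid t)&\leq 2/k.\label{eq:rholow}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:gauss}, $\max_x|\eta_x|\leq m$ except with probability $2M/m$. By \eqref{eq:RK}, all of the numbers $q_x+\eta_x^2-r^2$ lie in $[-2rm,2rm+m^2]$, again except with probability $2M/m$. This proves \eqref{eq:blanket}.

Take $m=kM/3$ and $r=3m$. Off the event in \eqref{eq:blanket} every $q_x(r)$ is positive, so $\rho\leq r$. This proves \eqref{eq:rhoup}.

For \eqref{eq:rholow} we may assume $k\geq2$. Put $r=M/k$. If $\rho<r$ then every $q_x(r)$ is positive. By \eqref{eq:Zhai} and \eqref{eq:cheb} this has probability at most $4\sigma^2/M^2$. By \eqref{eq:hit} it has probability at most $M^2/(2k^2\sigma^2)$. The geometric mean of these two bounds is $\sqrt2/k$.
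\end{proof}

\subsection{The cover time theorem}

We need one more estimate, which says that $W$ cannot be much smaller than its Gaussian approximation. Let $M_0$ and $\sigma_0$ be the deterministic values of $M$ and $\sigma$ at $t=0$.

\begin{lemma}\label{lem:small}
If $0<u\leq\frac1{100}$, then $\P(W\leq u)\leq C(u/M_0)^{2/3}$.
\end{lemma}

\begin{proof}
On $\{W\leq u\}$ each ratio $\beta_{ij}/c_{ij}$ lies between $(1-u)^2$ and $(1+u)^2$. By Rayleigh monotonicity and the Sudakov--Fernique inequality, on this event
\begin{equation}\label{eq:compare}
1-u\leq M/M_0\leq 1+u,\qquad 1-u\leq\sigma/\sigma_0\leq1+u .
\end{equation}
Let $z$ be a vertex at which $\sigma_0$ is attained. On $\{W\leq u\}$ we have $|w_z-1|\leq u$ and $R(z)\geq(1-u)^2\sigma_0^2$. So Lemma~\ref{lem:one}(i) gives
\begin{equation}\label{eq:small1}
\P(W\leq u)\leq u/\sigma_0 .
\end{equation}
We may assume $u\leq M_0/100$, and we claim that then
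\begin{equation}\label{eq:small2}
\P(W\leq u)\leq C\sigma_0^2/M_0^2 .
\end{equation}
The lemma follows by multiplying the $\frac23$ power of \eqref{eq:small1} by the $\frac13$ power of \eqref{eq:small2}.

To prove \eqref{eq:small2}, take $r=\max(1,M_0)$ and $\tau=\tau_r$. Let $x$ minimise $L^x_\tau$, with ties broken by a fixed order. Suppose $W\leq u$. By \eqref{eq:Zhai}, \eqref{eq:cheb}, and \eqref{eq:compare}, except with probability $C\sigma_0^2/M_0^2$ there is a vertex $y$ with $\sqrt{q_y(r)}\leq r-M_0/3$. The function $\sqrt{1+s^2}$ has slope at least $\frac12$ for $s\geq\frac23$. Hence, by \eqref{eq:Lq},
\begin{equation}
L^y_\tau w_y\leq\sqrt{1+q_y(r)}+u\leq\gamma-M_0/6+u\leq\gamma .
\end{equation}
Moreover $L^x_\tau\leq L^y_\tau$, $w_x\leq(1+3u)w_y$, and $u\gamma\leq\sqrt2M_0/100$. Therefore
\begin{equation}
L^x_\tau w_x\leq\gamma-M_0/6+4u\gamma<\gamma-M_0/10 .
\end{equation}
Since $\sigma\leq2\sigma_0$ on $\{W\leq u\}$, \eqref{eq:select} shows that this occurs with probability at most $400\sigma_0^2/M_0^2$.
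\end{proof}

\begin{theorem}\label{thm:cover}
There is a universal constant $C$ with the following property. Consider the VRJP on any network, and let $\rho$ and $W$ be as in \eqref{eq:rhoW}. Then, for all $u>0$ and $K\geq1$,
\begin{align}
\P(\rho\leq u,\ W>Ku)&\leq CK^{-1/2},\label{eq:cover1}\\
\P(W\leq u,\ \rho>Ku)&\leq CK^{-1/3}.\label{eq:cover2}
\end{align}
\end{theorem}

\begin{proof}
We begin with \eqref{eq:cover1}. Let $k\geq1$, and set
\begin{equation}
m=k^2u,\qquad r=\max(1,6m),\qquad \tau=\tau_r,\qquad \theta=3m/r .
\end{equation}
Note that $\theta\leq\frac12$ and $\theta\leq 3rm$. The quantity $Y_i=r^2/((L^i_\tau)^2-1)$ is an $\cF_\tau$-measurable estimate of $w_i^2$. Let $x$ maximise $|Y_x-1|$, with ties broken by a fixed order.

By \eqref{eq:rholow}, $\P(\rho\leq u,\ M>ku)\leq2/k$. On $\{M\leq ku\}$ we have $M\leq m/k$ and $\sigma\leq\sqrt{2\pi}\,m/k$. So by \eqref{eq:blanket} and \eqref{eq:select}, outside a further event of probability at most $4/k+2\pi/k^2$,
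\begin{equation}\label{eq:good}
\max_i|q_i(r)-r^2|\leq3rm=\theta r^2,\qquad |L^x_\tau w_x-\gamma|\leq m .
\end{equation}
It suffices to show that \eqref{eq:good} implies $W\leq33m$, and then to take $K=33k^2$.

Assume \eqref{eq:good}. Since $w_i^2=Y_iq_i(r)/r^2$, the first bound gives
\begin{equation}\label{eq:estimate}
|w_i^2-Y_i|\leq\theta Y_i\leq\theta+\theta|Y_x-1|\qquad\text{for all }i .
\end{equation}
By \eqref{eq:Lq} and both bounds in \eqref{eq:good},
\begin{equation}
|w_x^2-1|\leq3rm+2\gamma m+m^2\leq7rm .
\end{equation}
Applying \eqref{eq:estimate} at $i=x$ now gives $|Y_x-1|\leq20rm$. Applying it at a general vertex gives
\begin{equation}
\max_i|w_i^2-1|\leq\tfrac32|Y_x-1|+\theta\leq33rm .
\end{equation}
For $w>0$ we have $|w^2-1|\geq\max(|w-1|,|w-1|^2)$. Thus $W\leq33m$ if $r=1$, and $W^2\leq198m^2$ if $r=6m$. This proves \eqref{eq:cover1}.

We turn to \eqref{eq:cover2}. Suppose first that $u>\frac1{100}$, and take $r=Ku$. If $\rho>r$, some vertex is unvisited at time $\tau_r$. Let $x$ be the first such vertex in a fixed order, when there is one. Then $L^x_{\tau_r}=1$, so $\psi_x$ has conditional mean $1/\gamma$ by \eqref{eq:mart}. On the other hand $W\leq u$ forces $\psi_x\geq1/(1+u)$. Markov's inequality gives
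\begin{equation}
\P(W\leq u,\ \rho>Ku)\leq(1+u)/\gamma\leq101/K .
\end{equation}

Now let $u\leq\frac1{100}$. If $u\leq M_0/\sqrt K$, then \eqref{eq:cover2} follows from Lemma~\ref{lem:small}. Otherwise \eqref{eq:compare} gives $M\leq2\sqrt K\,u$ on $\{W\leq u\}$. The event in \eqref{eq:cover2} then implies $\rho>\sqrt KM/2$, which has probability at most $24/\sqrt K$ by \eqref{eq:rhoup}.
\end{proof}

\section{Tails of the mixing field}\label{sec:tails}

In this section $d\geq3$. We write $\T_n=(\Z/n\Z)^d$, $n\geq3$, for the torus, and give each nearest-neighbour edge the same weight $\beta$.

\subsection{Chains of cubes}

Let $Q\subset\Z^d$ be a cube with $s$ vertices on each side, and let $\mu,\mu'$ be probability measures on $Q$. The least energy $\sum_e\vartheta_e^2$ of a flow $\vartheta$ in $Q$ from $\mu$ to $\mu'$ is
\begin{equation}
\mathcal E_Q(\mu,\mu')=(\mu-\mu',(-\Delta_Q)^{-1}(\mu-\mu')),
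\end{equation}
where $\Delta_Q$ is the graph Laplacian of $Q$. The eigenvalues of $-\Delta_Q$ are indexed by $k\in\{0,\dots,s-1\}^d$ and are at least $4|k|^2/s^2$. The normalised eigenfunctions are products of cosines, and are bounded by $(2/s)^{d/2}$. Since $d\geq3$, it follows that
\begin{equation}\label{eq:flows}
\mathcal E_Q(\mu,\mu')\leq C,\qquad \mathcal E_Q(\mu,\mu')\leq s^2\sum_{z\in Q}(\mu(z)-\mu'(z))^2 .
\end{equation}

A \emph{chain} is a sequence of cubes $Q_1,\dots,Q_m$ with sides $s_1,\dots,s_m\geq2$ such that
\begin{equation}\label{eq:chain}
|Q_i\cap Q_{i+1}|\geq6^{-d}\max(|Q_i|,|Q_{i+1}|).
\end{equation}
Given $\beta_1>0$, we make $\bigcup_iQ_i$ into a network by giving each edge the weight $\beta_1$ times the number of cubes that contain it.

\begin{lemma}\label{lem:chain}
There is $c_1\in(0,\frac12]$ such that the following holds for every chain rooted at a point $a\in Q_1$. If $2\leq p\leq c_1\beta_1$, then for every vertex $z$,
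\begin{equation}
\|w_z\|_p\leq\exp\Big(\frac{Cp}{\beta_1}\Big(1+\sum_{i<m}s_i^{2-d}\Big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $N_i$ be the maximum of $\|w_z\|_p^2$ over $z\in Q_1\cup\dots\cup Q_i$. Let $\mu_0=\delta_a$, and let $\mu_j$ be uniform on $Q_j\cap Q_{j+1}$ for $1\leq j<m$.

Fix $z\in Q_i$. For $j<i$ let $\vartheta^j$ be the minimal flow in $Q_j$ from $\mu_{j-1}$ to $\mu_j$. Let $\vartheta^i$ be the minimal flow in $Q_i$ from $\mu_{i-1}$ to $\delta_z$. By \eqref{eq:flows} and \eqref{eq:chain}, the first and last of these flows have energy at most $C$, and the others have energy at most $Cs_j^{2-d}$. Their sum is a unit flow from $a$ to $z$. By Thomson's principle and the Cauchy--Schwarz inequality on each edge,
\begin{equation}
R(z)\leq\frac1{\beta_1}\sum_{j\leq i}\ \sum_{\{u,v\}\subset Q_j}(\vartheta^j_{uv})^2\,w_uw_v .
\end{equation}
For $u,v\in Q_j$ we have $\|w_uw_v\|_{p/2}\leq N_j$. Since $N_j$ is increasing in $j$, \eqref{eq:ward2} and Minkowski's inequality give
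\begin{equation}
N_i\leq1+\kappa\Big(2N_i+\sum_{j<i}s_j^{2-d}N_j\Big),\qquad\kappa=\frac{Cp}{\beta_1}.
\end{equation}
Choose $c_1$ so that $\kappa\leq\frac14$. As $N_i$ is finite, the term $2\kappa N_i$ can be moved to the left. Induction on $i$ then gives $N_i\leq(1-2\kappa)^{-1}\prod_{j<i}(1+2\kappa s_j^{2-d})$.
\end{proof}

We also need a bound for a single edge whose weight $\beta_e$ may be small. In this case $R(x)=w_x/\beta_e$, so \eqref{eq:ward2} gives $\|w_x\|_p^2\leq1+2p\|w_x\|_p/\beta_e$. Hence
\begin{equation}\label{eq:edge}
\|w_x\|_p\leq1+2p/\beta_e\qquad(p\geq2).
\end{equation}

\subsection{High moments from thin cones}

\begin{proposition}\label{prop:moments}
There is $c_2>0$ such that, if $p=c_2\beta\geq2$, then for all $x\in\T_n$ and all integers $r\geq8$,
\begin{equation}
\|w_x\|_{p\,r^{d-1}}\leq e^{Cr}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\beta_1=\beta/C_1$, where $C_1$ is fixed in Step~4, and let $p=c_1\beta_1$. Let
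\begin{equation}
\mathcal V=\{0,\tfrac1r,\dots,\tfrac{r-1}r\}^{d-1}.
\end{equation}

\emph{Step 1: the cones.} Fix an integer $\ell\geq1$. For each $v\in\mathcal V$ we construct a network $\mathcal B_v$ with two terminals, together with a map to $\Z^d$ that sends the terminals to $0$ and $\ell e_1$. For integers $0\leq h\leq\ell$ put
\begin{equation}
\delta(h)=\min(h,\ell-h),\qquad P_v(h)=(h,\lfloor\delta(h)v\rfloor)\in\Z\times\Z^{d-1}.
\end{equation}
Then $|P_v(h)-P_v(h')|_\infty\leq|h-h'|$.

Call $h\in\{0,\dots,\ell-1\}$ \emph{outer} if $j(h)=\min(h+1,\ell-h)$ is at most $r$. For each outer $h$, join $P_v(h)$ to $P_v(h+1)$ by a shortest lattice path. This path has at most $d$ edges. Give each of them the weight
\begin{equation}\label{eq:outer}
\beta_1\,(j(h)/r)^{d-1}.
\end{equation}

If $\ell\leq2r$, every $h$ is outer. If $\ell>2r$, it remains to join $P_v(r)$ to $P_v(\ell-r)$. Define
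\begin{equation}
h_1=r,\qquad n_i=\lceil\delta(h_i)/r\rceil,\qquad h_{i+1}=\min(h_i+n_i,\ell-r),
\end{equation}
stopping when $h_m=\ell-r$. Let $Q_i=P_v(h_i)+[-2n_i,2n_i]^d$. Since $\delta(h_i)\geq r\geq8$,
\begin{equation}\label{eq:ni}
\delta(h_i)/r\leq n_i\leq2\delta(h_i)/r\leq\delta(h_i)/4 .
\end{equation}
It follows that $\frac38\leq n_{i+1}/n_i\leq\frac52$. The intersection $Q_i\cap Q_{i+1}$ contains the cube of radius $\min(n_i,n_{i+1})$ about $P_v(h_{i+1})$. Hence $(Q_i)$ is a chain, and we give it the parameter $\beta_1$.

Let $\mathcal B_v$ consist of disjoint copies of these paths and of this chain, glued end to end at single vertices.

\emph{Step 2: the cost of one cone.} Root $\mathcal B_v$ at its first terminal, and let $z$ be the second. By the cut vertex property, $\|w_z\|_p$ is the product of the norms for the individual edges and for the chain.

By \eqref{eq:edge} and $2p\leq\beta_1$, an edge of weight \eqref{eq:outer} contributes at most $2(r/j)^{d-1}$. Each $j\in\{1,\dots,r\}$ occurs for at most $2d$ edges. As $r^r/r!\leq e^r$, the edges contribute at most $e^{Cr}$ in total.

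For the chain, \eqref{eq:ni} gives $\delta(h)\leq2rn_i$ when $h_i\leq h<h_{i+1}$. There are exactly $n_i$ such values of $h$ when $i\leq m-2$. Since $d\geq3$,
\begin{equation}
\sum_{i}n_i^{2-d}\leq2+2\sum_{\delta\geq r}\Big(\frac{2r}{\delta}\Big)^{d-1}\leq Cr .
\end{equation}
By Lemma~\ref{lem:chain} the chain also contributes at most $e^{Cr}$. Thus
\begin{equation}\label{eq:onecone}
\|w_z\|_p\leq e^{Cr}.
\end{equation}

\emph{Step 3: the cones fit into the lattice.} We claim that the networks $\mathcal B_v$, $v\in\mathcal V$, together put weight at most $C\beta_1$ on any edge of $\Z^d$. Let $(h',y)$ be an endpoint of the edge.

Suppose that the edge lies on the path for an outer $h$ and a direction $v$. Then $|h-h'|\leq1$ and $|y-\delta(h)v|_\infty\leq2$. Since $\delta(h)\geq j(h)-1$, for each such $h$ there are at most $(Cr/j(h))^{d-1}$ possible directions. By \eqref{eq:outer} the paths contribute at most $C\beta_1$.

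Suppose that the edge lies in the cube $Q_i$ for a direction $v$. Then $|h'-h_i|\leq2n_i\leq\delta(h_i)/2$. So by \eqref{eq:ni}, $n_i$ is comparable to $\delta(h')/r$. All such $h_i$ lie within $C\delta(h')/r$ of $h'$, and $h_{i+1}-h_i=n_i$ for $i\leq m-2$. This leaves at most $C$ values of $i$. For each of them
\begin{equation}
|y-\delta(h_i)v|_\infty\leq2n_i+1\leq5\delta(h_i)/r,
\end{equation}
which leaves at most $11^{d-1}$ directions. This proves the claim.

\emph{Step 4: recombination.} We may take $a=0$ and $x=(\ell_1,\dots,\ell_d)\neq0$ with $0\leq\ell_\alpha<n$. For each $v$, glue end to end the networks $\mathcal B_v$ of the non-zero lengths $\ell_\alpha$. Map them into $\Z^d$ along the successive coordinate directions, so that the last terminal $z_v$ is sent to $x$. Next glue these $k=r^{d-1}$ networks together at their first terminals, and take this vertex as the root. Call the result $(\Lambda',\beta')$.

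Let $\pi\colon\Lambda'\to\T_n$ be the map to $\Z^d$ followed by reduction modulo $n$. The image in $\Z^d$ lies in a box of side $Cn$. So Step~3 gives $\pi_*\beta'\leq C_1\beta_1$ for a constant $C_1$ that depends only on $d$. With this choice of $C_1$ we have $\pi_*\beta'\leq\beta$.

Write $\E'$ for expectation in $\Lambda'$. By the cut vertex property the variables $\psi_{z_v}$ are independent, and by \eqref{eq:onecone} they satisfy $\E'w_{z_v}^p\leq e^{Crp}$. Apply Corollary~\ref{cor:mono} with $f(y)=y^{-kp}$, and then the inequality of arithmetic and geometric means:
\begin{equation*}
\E w_x^{kp}\leq\E'\Big[\Big(\frac1k\sum_{v\in\mathcal V}\psi_{z_v}\Big)^{-kp}\Big]\leq\prod_{v\in\mathcal V}\E'w_{z_v}^p\leq e^{Crkp}.\qedhere
\end{equation*}
\end{proof}

\subsection{Deep valleys}

For the lower bounds we use the random potential $V_i=\sum_j\beta_{ij}\psi_j/\psi_i$, whose law is described in Appendix~\ref{app:potential}.

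\begin{lemma}\label{lem:valley}
Let $\beta\geq1$ and let $k\geq1$ be an integer. Let $B_i=x_i+[-k,k]^d$, $1\leq i\leq m$, be boxes in $\T_n\setminus\{a\}$ at mutual graph distance at least two. Then, for $y\geq1$,
\begin{equation}
\P\big(\min_i\psi_{x_i}\leq y\,2^{-k-1}\big)\geq\Big(1-\frac1y\Big)\Big(1-\big(1-e^{-C\beta k^d}\big)^m\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $U=\bigcup_iB_i$. Let $A_i$ be the event that $4d\beta\leq V_z\leq4d\beta+1$ for all $z\in B_i$. For these values of $V$ the matrix $H_{B_i}$ in Lemma~\ref{lem:V} has spectrum in $[2d\beta,6d\beta+1]$. So the density \eqref{eq:Vdens} for $B_i$ is at least $e^{-C\beta|B_i|}$ there, and $\P(A_i)\geq e^{-C\beta k^d}$. The density for $U$ factorises over the boxes, so the events $A_i$ are independent.

On $A_i$, the value of $\psi$ at each $z\in B_i$ is at most half of its average over the neighbours of $z$. Thus, if $S_j$ is a simple random walk from $x_i$, then $2^{-j}\psi_{S_j}$ is a submartingale until the walk leaves $B_i$. Leaving takes at least $k+1$ steps. Hence
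\begin{equation}
\psi_{x_i}\leq2^{-k-1}\sum_z\omega_i(z)\psi_z\qquad\text{on }A_i,
\end{equation}
where $\omega_i$ is the exit distribution. It is deterministic and supported outside $U$. By Lemma~\ref{lem:V}, $\E[\psi_{x_i}\mid V_U]\leq2^{-k-1}$ on $A_i$. Now apply Markov's inequality, conditionally on $V_U$, to the first $i$ for which $A_i$ occurs.
\end{proof}

\begin{theorem}\label{thm:tail}
Let $d\geq3$. There are $\beta_0,c,C>0$, depending only on $d$, such that for all $\beta\geq\beta_0$, $n\geq3$, $x\in\T_n$, and $T\geq1$,
\begin{equation}\label{eq:tailup}
\P(t_x\geq T)\leq\P(t_x\leq-T)\leq e^{-c\beta T^d}.
\end{equation}
If moreover $T\leq\frac13|x-a|_\infty$, where $|\cdot|_\infty$ is the distance on the torus, then
\begin{equation}\label{eq:taillow}
\P(t_x\leq-T)\geq e^{-C\beta T^d}.
\end{equation}
\end{theorem}

\begin{proof}
The first inequality in \eqref{eq:tailup} follows from Lemma~\ref{lem:one}(ii). Let $C_2$ be the constant in Proposition~\ref{prop:moments}. For $T\geq16C_2$ take $r=\lfloor T/(2C_2)\rfloor$. Markov's inequality gives
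\begin{equation}
\P(t_x\leq-T)\leq\exp\big(c_2\beta r^{d-1}(C_2r-T)\big)\leq e^{-c\beta T^d}.
\end{equation}

For smaller $T$, apply Lemma~\ref{lem:chain} to the single cube $\{0,\dots,n-1\}^d$, and pass to the torus by Theorem~\ref{thm:mono}. If $c_3$ is small and $c_3\beta\geq2$, this gives
\begin{equation}\label{eq:lowmoment}
\|w_x\|_{c_3\beta}\leq e^{1/2}.
\end{equation}
Thus $\P(t_x\leq-T)\leq e^{-c_3\beta T/2}$ for $T\geq1$, which covers $1\leq T\leq16C_2$.

For \eqref{eq:taillow}, apply Lemma~\ref{lem:valley} with one box centred at $x$, with $y=2$, and with $k=\lceil T/\log2\rceil<3T$.
\end{proof}

\section{Application to cover times: the torus}\label{sec:torus}

We now combine Theorems~\ref{thm:cover} and~\ref{thm:tail}. Recall that $N_\cov$ is the number of jumps up to time $T_\cov$.

\begin{theorem}\label{thm:torus}
Let $d\geq3$, fix $\beta\geq\beta_0(d)$, and put $\lambda_n=(\beta^{-1}\log n)^{1/d}$. There are $c,C>0$, depending only on $d$, such that the following holds for the VRJP on $\T_n$. With probability tending to one as $n\to\infty$, each of
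\begin{equation}
-\min_{x\in\T_n}t_x,\qquad \log L^a_{T_\cov},\qquad \log\frac{T_\cov}{n^d},\qquad \log\frac{N_\cov}{n^d}
\end{equation}
lies between $c\lambda_n$ and $C\lambda_n$.
\end{theorem}

\begin{proof}
All estimates on random variables below hold with probability tending to one.

We start with the field. A union bound in \eqref{eq:tailup} gives $\max_x|t_x|\leq C\lambda_n$. For the lower bound take $k=\lfloor c\lambda_n\rfloor$, with $c$ so small that $e^{-C\beta k^d}\geq1/n$ in Lemma~\ref{lem:valley}. For large $n$ the torus contains $n^2$ admissible boxes. With $y=2^{k/2}$ the lemma gives $\min_x\psi_x\leq2^{-k/2}$. This proves the first claim, and it shows that
\begin{equation}
e^{c\lambda_n}\leq W\leq e^{C\lambda_n}.
\end{equation}

Apply Theorem~\ref{thm:cover} with $K=e^{c\lambda_n/3}$. We obtain $r_-<\rho<r_+$, where $r_-=e^{c'\lambda_n}$ and $r_+=e^{C'\lambda_n}$. This proves the second claim. It also shows that
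\begin{equation}\label{eq:sandwich}
\tau_{r_-}\leq T_\cov\leq\tau_{r_+}.
\end{equation}

It remains to estimate the time and the number of jumps at $\tau=\tau_r$ for $r=r_\pm$. Lemma~\ref{lem:one}(ii) gives $\E\psi_x^2=\E w_x$. By \eqref{eq:mart}, Jensen's inequality, and \eqref{eq:lowmoment},
\begin{equation}\label{eq:Lmoments}
\E(L^x_\tau/\gamma)^2\leq\E\psi_x^2\leq C,\qquad \E(\gamma/L^x_\tau)^2\leq\E w_x^2\leq C .
\end{equation}
Consider the average of $L^x_\tau/\gamma$ over vertices, and the average of $L^x_\tau L^y_\tau/\gamma^2$ over edges. By \eqref{eq:Lmoments} both have bounded expectation. So do their reciprocals, by the inequality of arithmetic and harmonic means. Since $\gamma\to\infty$, both averages lie between $\gamma^{-1/4}$ and $\gamma^{1/4}$.

The elapsed time is $\tau=\sum_x(L^x_\tau-1)$. By \eqref{eq:vrjp}, the number of jumps up to time $s$ has the continuous compensator
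\begin{equation}
A_s=\beta\sum_{\{x,y\}}(L^x_sL^y_s-1).
\end{equation}
It can therefore be written as $\Pi(A_s)$, where $\Pi$ is a Poisson process of rate one, and $\Pi(A)/A\to1$ almost surely as $A\to\infty$. It follows that $\tau$ and the number of jumps up to time $\tau$ both lie between $n^d\gamma^{1/2}$ and $n^d\gamma^3$. Together with \eqref{eq:sandwich}, this proves the last two claims.
\end{proof}

\appendix

\section{The random potential}\label{app:potential}

The two lemmas in this appendix are known. The potential $V$ was introduced by Sabot, Tarr\`es, and Zeng~\cite{STZ}. Its marginal and conditional laws are in~\cite{SZ,LW}, and the variable $b$ is the effective weight of~\cite{Pou}. The rescaling in the proof of Lemma~\ref{lem:V} is from~\cite{DMR}. We give proofs in our normalisation.

For $i\in\Lambda$ let $V_i=\sum_j\beta_{ij}\psi_j/\psi_i$, and let $H=\operatorname{diag}(V)-\beta$. Subscripts that are sets denote submatrices. Let $\Psi=\operatorname{diag}(\psi)$, and let $\cL$ be the positive semidefinite Laplacian of the conductances $c_{ij}$. Then
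\begin{equation}\label{eq:VH}
H\psi=0,\qquad \cL=\Psi H\Psi,\qquad \sum_{\{i,j\}}\beta_{ij}\cosh(t_i-t_j)=\frac12\sum_iV_i .
\end{equation}

Let $U\subset\Lambda\setminus\{a\}$ be non-empty. The matrix $\cL_U$ is positive definite, and hence so is $H_U$. Moreover
\begin{equation}\label{eq:solve}
\psi_U=H_U^{-1}\beta_{U,U^c}\psi_{U^c}.
\end{equation}
Conversely, whenever $H_U$ is positive definite, its inverse has non-negative entries that are positive within each component of $U$. So \eqref{eq:solve} defines a positive vector. Thus, for fixed $t_{U^c}$, the map $t_U\mapsto V_U$ is a bijection onto $\{V_U:H_U>0\}$. Its Jacobian matrix is $-\Psi_U^{-1}H_U\Psi_U$, and therefore
\begin{equation}\label{eq:jac}
dV_U=\det H_U\;dt_U .
\end{equation}

\begin{lemma}\label{lem:V}
Let $\zeta_i=\sum_{j\notin U}\beta_{ij}$ for $i\in U$. On $\{H_U>0\}$ the vector $V_U$ has density
\begin{equation}\label{eq:Vdens}
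\frac{1}{(2\pi)^{|U|/2}\sqrt{\det H_U}}\exp\Big(-\frac12\sum_{i\in U}V_i-\frac12(\zeta,H_U^{-1}\zeta)+\sum_{\{i,j\}\cap U\neq\emptyset}\beta_{ij}\Big).
\end{equation}
Moreover $\E[\psi_y\mid V_U]=1$ for every $y\notin U$.
\end{lemma}

\begin{proof}
Let $\ell\in[1,\infty)^\Lambda$ be equal to one off $U$, and let $\tilde\beta_{ij}=\beta_{ij}\ell_i\ell_j$. Substitute $\tilde t=t-\log\ell$ in $\nu^{\tilde\beta}_a(d\tilde t)$. This leaves the conductances unchanged. Since $\nu^{\tilde\beta}_a$ has total mass one,
\begin{equation}
\E\exp\Big(-\frac12\sum_{i\in U}(\ell_i^2-1)V_i\Big)=\exp\Big(-\sum_{\{i,j\}}\beta_{ij}(\ell_i\ell_j-1)\Big)\prod_{i\in U}\ell_i^{-1}.
\end{equation}
So the law of $V_U$ is the same for every root outside $U$. The change of root formula then gives $\E[\psi_yF(V_U)]=\E F(V_U)$, which is the second claim.

The law of $V_U$ is also unchanged if $U^c$ is merged into the root. In the merged network $V_a=(\zeta,H_U^{-1}\zeta)$. The matrix-tree theorem gives $D=\det\cL_U=\det H_U\prod_{i\in U}\psi_i^2$. Now \eqref{eq:Vdens} follows from \eqref{eq:nu}, \eqref{eq:VH}, and \eqref{eq:jac}.
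\end{proof}

\begin{lemma}\label{lem:IG}
Let $x\neq a$ and $b=w_x/R(x)$. Conditionally on $b$, the variable $t_x$ has the density \eqref{eq:IG}.
\end{lemma}

\begin{proof}
Let $U=\Lambda\setminus\{a,x\}$. If $U$ is empty the claim is \eqref{eq:nu}. Otherwise, the Schur complement of $\cL$ onto $\{a,x\}$ has off-diagonal entry $-1/R(x)$. By \eqref{eq:VH} this means that
\begin{equation}
b=\beta_{ax}+\beta_{aU}H_U^{-1}\beta_{Ux},
\end{equation}
which is a function of $V_U$. By \eqref{eq:solve}, both $V_a-b\psi_x$ and $V_x-b/\psi_x$ are also functions of $V_U$. Finally
\begin{equation}
D=\frac{\det\cL_U}{R(x)}=b\,\psi_x\det H_U\prod_{i\in U}\psi_i^2 .
\end{equation}
By \eqref{eq:VH} and \eqref{eq:jac}, the density of $(V_U,t_x)$ is therefore $e^{-b\cosh t_x-t_x/2}$ times a function of $V_U$.
\end{proof}

\end{document}
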